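\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qp}{\overline{\mathbb{Q}}_p}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\title{Local images of $p$-adic representations of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the action of a single decomposition group above $p$ on the $p$-adic Tate module of an abelian variety over a number field. Let $W$ be a strongly irreducible constituent, and take a place of good reduction where Frobenius has distinct eigenvalues on $W$. We prove that no local subrepresentation has a larger proportion of zero Hodge--Tate weights than $W$ itself. Hence no character splits off locally if both weights occur at some embedding, and $W$ is locally indecomposable if their multiplicities are coprime. This extends to arbitrary rank the results of Serre, Hida and Zhao on Greenberg's question. We apply it to hyperelliptic Jacobians with full Galois group. We also show that, for coprime multiplicities, Faltings' theorem on endomorphisms holds with the global Galois group replaced by one decomposition group.
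\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

Let $A$ be an abelian variety over a number field $K$ with absolute Galois group $\Gamma_K$. Fix a prime $p$ and put $V = T_p(A) \otimes_{\zz_p} \qp$. By Faltings' theorem \cite{Faltings}, the action of $\Gamma_K$ on $V$ is semisimple with commutant $\End_K(A) \otimes \qp$. We call a subrepresentation $W \subseteq V$ \textit{strongly irreducible} if it is irreducible under every open subgroup of $\Gamma_K$. After a finite extension of $K$, the space $V$ is a direct sum of such pieces.

Let $v \mid p$ be a place of good reduction, with residue field of order $p^a$, decomposition group $\Gamma_v$ and inertia group $I_v$. Each $\Gamma_v$-subrepresentation $U \subseteq V$ is crystalline with Hodge--Tate weights in $\{0, 1\}$, where the cyclotomic character has weight $1$. For a $\qq_p$-embedding $\sigma : K_v \to \qp$, put
$$D_\sigma(U) = (U \otimes_{\sigma, K_v} B_{\mathrm{dR}})^{\Gamma_v}, \qquad m_\sigma(U) = \dim \Fil^0 D_\sigma(U).$$
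Thus $m_\sigma(U)$ is the multiplicity of the weight $0$ at $\sigma$. If $U$ comes from a $p$-divisible group, it is the height minus the dimension \cite{Tate}. The crystalline Frobenius $\varphi$ gives a linear operator $\varphi^{-a}$ on $D_\sigma(U)$, whose eigenvalues we call the \textit{Frobenius eigenvalues} of $U$. For $U = V$ they are the usual Weil numbers of the reduction of $A$.

Open image theorems, such as those of Zarhin \cite{Zarhin02} and Yelton \cite{Yelton} for hyperelliptic Jacobians, say that the image of $\Gamma_K$ is as large as the geometry of $A$ allows. One would like to know whether the image of $\Gamma_v$ is also forced to be large. That image is usually reducible, because of the connected--\'etale sequence, so the question is whether the resulting extensions can split. For ordinary modular forms this is a question of Greenberg, and splitting is expected only in the presence of complex multiplication (see \cite{GV, CWE}).

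\subsection{Main result} \label{sec1.1}

For a $\Gamma_v$-subrepresentation $U \subseteq W$, let $n(U)$ be the number of Frobenius eigenvalues of $W$, counted with their multiplicities in $W$, which occur in $U$. If the Frobenius eigenvalues of $W$ are distinct, then $n(U) = \dim U$.

\begin{thm} \label{thm main}
Let $W \subseteq V$ be strongly irreducible of dimension $n$, and let $v \mid p$ be a place of good reduction.

a) For every $\Gamma_v$-subrepresentation $U \subseteq W$ and every $\sigma$, we have
$$m_\sigma(U) \leq \frac{n(U)}{n} \, m_\sigma(W).$$

b) Assume that the Frobenius eigenvalues of $W$ are distinct, and let $c$ be the greatest common divisor of $n$ and all the $m_\sigma(W)$. Then every direct summand of $W|_{\Gamma_v}$ has dimension divisible by $n / c$. In particular, there is no summand of dimension $1$ if $0 < m_\sigma(W) < n$ for some $\sigma$. If $c = 1$, then $W|_{\Gamma_v}$ is indecomposable and $\End_{\Gamma_v}(W) = \qp$.

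c) Assume that the Frobenius eigenvalues of $W$ are distinct and that $m_\sigma(W) < n$ for some $\sigma$. Then $W^{I_v} = 0$.
\end{thm}

There is no restriction on $p$, on the ramification of $v$, or on the Newton polygon.

For ordinary elliptic curves, the non-splitting is due to Serre \cite[Chapter IV, A.2.4]{Serre68}: a split Tate module makes the curve isogenous to a canonical lift. That argument requires the whole connected--\'etale sequence to split. The closest earlier work is that of Hida \cite{Hida}, extended by Zhao \cite{Zhao}, which treats a single $2$-dimensional ordinary constituent of an abelian variety with real multiplication. This is the case $n = 2$ of part (c). We know of no earlier general result for $n > 2$. Part (a) may also be compared with the key step of \cite{Faltings}, which shows that a $\Gamma_K$-stable $p$-divisible subgroup has dimension half its height, on average over the places above $p$. That step uses the global determinant character, which a local subrepresentation does not have.

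Our proof uses transcendence methods and torsion points of order prime to $p$. An endomorphism of the reduction of $A$ need not lift to $A$, but a multiple of it lifts analytically to the universal vector extension of $A$. If (a) fails, the image of such a lift in a suitable quotient has unexpectedly small dimension. The torsion points then satisfy so many congruences that they lie on a hypersurface of small degree, and a zero estimate turns this hypersurface into an abelian subvariety in characteristic zero.

The combination of an auxiliary function with a zero estimate follows Waldschmidt's work on analytic subgroups \cite{Waldschmidt}. Xie and Yang \cite{XY} recently used the $v$-adic concentration of Galois-stable sets of torsion points to lift homomorphisms from finite fields, in a new proof of Faltings' theorem. Lifts of Frobenius to jet spaces and vector extensions appear in the study of torsion points in \cite{Buium, DP}. Isolating one embedding of a coefficient field, as we do in \S\ref{sec5}, is familiar from applications of the analytic subgroup theorem such as \cite{BSW}.

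In \S\ref{sec2} we collect the facts we need about vector extensions and state a lifting theorem, Theorem \ref{thm lift}. The local half of its proof is in \S\ref{sec3} and the global half is in \S\ref{sec4}. Theorem \ref{thm main} is deduced in \S\ref{sec5}, and \S\ref{sec6} gives the local form of Faltings' theorem.

\subsection{Application to hyperelliptic Jacobians} \label{sec1.2}

Let $f \in K[x]$ have degree $d \geq 5$ and Galois group $S_d$, and let $J$ be the Jacobian of the curve $y^2 = f(x)$. Zarhin \cite{Zarhin00} proved that $\End(J_{\bar{K}}) = \zz$. The $2$-adic image of $\Gamma_K$ contains an open subgroup of the symplectic group \cite{Zarhin02}, and Yelton \cite{Yelton} bounded the level by lifting the standard representation of $S_d$. Theorem \ref{thm main} adds the following local information.

\begin{cor} \label{cor hyperelliptic}
Let $v$ be a place of good reduction for $J$, of residue characteristic $p$.

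a) The rank of $T_p(J)^{I_v}$ is at most half the $p$-rank of the reduction.

b) Suppose that the characteristic polynomial of Frobenius at $v$ is squarefree. Then every $p$-divisible subgroup of $J[p^\infty]$ over the integers of $K_v$ has dimension at least half its height. Moreover, $T_p(J) \otimes \qp$ has no $\Gamma_v$-summand of odd dimension, and $J$ has only finitely many points of $p$-power order over the maximal unramified extension of $K_v$.

c) The hypothesis of (b) holds at a set of places of density $1$. It holds whenever $d$ and $p$ are odd and $f$ reduces modulo $v$ to an irreducible polynomial of degree $d$.
\end{cor}

\begin{proof}
Since $\End(J_{\bar{K}}) = \zz$, the whole of $V$ is strongly irreducible, and $m_\sigma(V) = \frac{1}{2} \dim V$. For (a), take $U = V^{I_v}$ in Theorem \ref{thm main}(a). Here $m_\sigma(U) = \dim U$. The Frobenius eigenvalues of $U$ are $p$-adic units, so $n(U)$ is at most the $p$-rank. The three assertions of (b) follow from the three parts of the theorem.

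The $2$-adic image is Zariski dense in the group of symplectic similitudes, on which the discriminant of the characteristic polynomial is a nonzero function. The Chebotarev theorem for $2$-adic Lie extensions \cite{Serre81} then gives density $1$. In the last case of (c), Frobenius acts on $J[2]$ as a $d$-cycle in the standard representation. Its characteristic polynomial modulo $2$ is therefore $(X^d - 1)/(X - 1)$, which is separable.
\end{proof}

In particular, the hypothesis $T_p(J)^{I_v} = 0$ of the $p$-adic uniformization theorem of Iovita, Morrow and Zaharescu \cite{IMZ} holds at a set of places of density $1$.

\begin{rmk}
a) The hypothesis on eigenvalues cannot be dropped from Theorem \ref{thm main}(b). An elliptic curve over $\qq$ with supersingular reduction at $p \geq 5$ has $V$ equal to a sum of two characters over the unramified quadratic extension of $\qq_p$, where Frobenius is a scalar.

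b) The number $n/c$ cannot be improved in general. For the fourfolds of Mumford \cite{Mumford}, the space $V$ is a tensor product of three planes. At an ordinary place, inertia acts projectively through only one of them, and after a finite extension $V$ is locally a sum of four planes. Here $n = 8$ and $c = 4$.

c) We do not decide whether the Jacobians of Corollary \ref{cor hyperelliptic} can have proper local summands of even dimension. We also do not treat places of potentially bad reduction.
\end{rmk}

\section{Preliminaries} \label{sec2}

Put $g = \dim A$ and $L = K_v$. Let $R$ be the ring of integers of $L$, with uniformizer $\varpi$ and residue field $\kappa$. Let $\cA$ be the abelian scheme over $R$ extending $A_L$, and let $\pi$ be the Frobenius endomorphism of its special fiber $A_\kappa$. A hat denotes the $p$-adic formal completion of an $R$-scheme.

\subsection{The space $H(A)$} \label{sec2.1}

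The \textit{universal vector extension} of $A$ is an exact sequence
$$0 \to F(A) \to A^\natural \to A \to 0,$$
where $F(A)$ is a vector group of dimension $g$. Every extension of $A$ by a vector group is a pushout of it along a unique linear map. Consequently $A^\natural$ has no nonzero homomorphism to a vector group. The construction is functorial, and it extends to a sequence $0 \to \cF \to \cA^\natural \to \cA \to 0$ over $R$ \cite[Chapter I]{MM}.

The space $H(A) = \Lie(A^\natural)$ is the first de Rham homology of $A$, and we regard $F(A)$ as a subspace of it. The functor $H$ is exact on abelian varieties up to isogeny. We use the following standard facts.

\begin{prop} \label{prop crystalline}
\

a) The space $H(A)_L$ is canonically the first crystalline homology of $A_\kappa$ with scalars extended to $L$. In particular, $\End(A_\kappa)$ acts on it, and the image of an endomorphism $\beta$ is the crystalline homology of the abelian variety $\beta(A_\kappa)$.

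b) We have $D_\sigma(V) = H(A) \otimes_{K, \sigma} \qp$, compatibly with $\End_K(A)$. Under this identification, $\Fil^0$ is spanned by $F(A)$ and $\varphi^{-a}$ acts as $\pi$.

c) Suppose that $\beta \in \End(A_\kappa)$ lifts to an endomorphism $\beta_2$ of $\cA \otimes R/p^2$. Then $\beta_2^\natural$ lifts to an endomorphism $\psi$ of the formal group scheme $\widehat{\cA^\natural}$ whose differential is the action of $\beta$ on $H(A)_L$. Every $\beta$ lifts modulo $p^2$ after multiplication by a power of $p$.
\end{prop}

Part (a) is the comparison of Berthelot and Ogus \cite[\S2]{BO}, and (b) is the crystalline comparison theorem \cite{Fontaine, Tsuji}. Part (c) expresses the fact that the universal extension is a crystal whose Lie algebra is crystalline homology \cite[Chapter II]{MM}. It applies because the ideal $(p^2)$ has nilpotent divided powers in each ring $R/p^r$, also when $p = 2$. The last sentence is Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz}. Note that $\psi$ need not preserve $\cF$.

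\subsection{The groups $A^\natural / \Phi$} \label{sec2.2}

Fix a $K$-subspace $\Phi \subseteq F(A)$, and put
$$G = A^\natural / \Phi, \qquad \delta = \dim G = 2g - \dim \Phi.$$
Dividing $\cA^\natural$ by the saturated submodule $\Phi_L \cap \cF(R)$ gives a model $\cG$ of $G_L$. It is an extension of $\cA$ by a vector group $\cV$. If $N$ is prime to $p$, then $\cG[N] \cong \cA[N]$ is finite \'etale over $R$.

A torsor under a vector group is the complement of a divisor $\infty$ in a projective bundle. Given a line bundle $\cL$ on the base, we say that a section of its pullback has \textit{fiber degree} at most $D$ if it is locally a polynomial of degree at most $D$ in the vector coordinates. These are exactly the sections of $\cL \otimes \mathcal{O}(D\infty)$ on the projective bundle.

Choose a symmetric ample line bundle $\cL$ on $A$ and extend it to $\cA$. After replacing $\cL$ by a power, $\cL \otimes \mathcal{O}(\infty)$ is very ample on the compactifications of $G$ and $\cG$. Choose a $K$-basis $X_0, \ldots, X_\nu$ of its sections which is also a basis of its sections over $R$. This gives compatible embeddings $G \subset \mathbb{P}^\nu_K$ and $\cG \subset \mathbb{P}^\nu_R$. A form of degree $D$ in the $X_i$ defines a section of $\cL^D$ of fiber degree at most $D$.

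Let $h$ be the absolute logarithmic Weil height on $\mathbb{P}^\nu$. Fix a prime $\ell \neq p$. From now on $N > 1$ is a power of $\ell$, and $C, C_1, C_2$ denote positive constants which depend only on the data that have been fixed. The value of $C$ may change from line to line.

\begin{lemma} \label{lemma height}
We have $h(x) \leq C \log N$ for all $x \in G[N](\bar{K})$.
\end{lemma}

\begin{proof}
Multiplication by $\ell$ maps each fiber of $G \to A$ onto another fiber by an affine isomorphism. It therefore extends to the compactification and pulls $\infty$ back to $\infty$. A height $h_\infty$ attached to this divisor thus satisfies $h_\infty(\ell x) = h_\infty(x) + O(1)$, which gives $h_\infty(x) = O(\log N)$ on $G[N]$. A height $h_{\cL}$ attached to $\cL$ is bounded on the torsion points of $A$, and $h = h_{\cL} + h_\infty + O(1)$.
\end{proof}

Fix an embedding $\bar{K} \subset \cc$. Recall that every quotient of $A_{\cc}$ is defined over $\bar{K}$.

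\begin{lemma} \label{lemma quotients}
Let $G''$ be a nonzero quotient of $G_{\cc}$. Then $G''$ is a vector extension of a nonzero quotient $A''$ of $A_{\cc}$. If $\Phi''$ is the image of $\Phi_{\cc}$ in $H(A'')$, then
$$\dim G'' \leq 2 \dim A'' - \dim \Phi''.$$
\end{lemma}

\begin{proof}
The image in $G''$ of the vector part of $G$ is a vector group, and the quotient $A''$ of $G''$ by it is a quotient of $A_{\cc}$. Universality gives a homomorphism $u : (A'')^\natural \to G''$ over $A''$. The composites $A^\natural \to G \to G''$ and $A^\natural \to (A'')^\natural \to G''$ differ by a homomorphism to a vector group, so they are equal. Hence $u$ is surjective and kills the vector subgroup $\Phi''$. This gives the inequality and shows that $A'' \neq 0$.
\end{proof}

\subsection{The lifting theorem} \label{sec2.3}

The next result says that if $\Phi$ has small image in a quotient of the reduction of $A$, then it has proportionally small image in a quotient of $A$ itself.

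\begin{thm} \label{thm lift}
Let $\Phi \subseteq F(A)$ be a $K$-subspace. Let $\beta \in \End(A_\kappa)$ be an endomorphism which is not an isogeny, and put $Z = \beta H(A)_L$. Then there is a nonzero quotient $A''$ of $A_{\bar{K}}$ such that the image $\Phi''$ of $\Phi_{\bar{K}}$ in $H(A'')$ satisfies
$$\frac{\dim \Phi''}{\dim H(A'')} \leq \frac{\dim \Phi - \dim (\Phi_L \cap Z)}{\dim H(A) - \dim Z}.$$
\end{thm}

We keep this notation throughout \S\ref{sec3} and \S\ref{sec4}, and put
$$z = \dim \beta(A_\kappa), \qquad e = 2z - \dim(\Phi_L \cap Z).$$
Thus $\dim Z = 2z$, and $e$ is the dimension of the image of $Z$ in $\Lie(G)_L$.

\section{Lifting to $R / p^r$} \label{sec3}

Multiplying $\beta$ by a power of $p$ does not change $Z$, so we may assume that $\beta$ has a lift $\psi$ as in Proposition \ref{prop crystalline}(c). Composing $\psi$ with the projection gives a homomorphism
$$\Psi : \widehat{\cA^\natural} \to \widehat{\cG}$$
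whose differential has rank $e$. We will show that, modulo $p^r$, each translate of the image of $\Psi$ imposes about as few conditions on forms as an algebraic variety of dimension $e$ would.

\subsection{The kernel of $\Psi$} \label{sec3.1}

For a smooth commutative group scheme over $R$, the exponential identifies the polydisc $p^2 \Lie$ with the kernel of reduction modulo $p^2$, and it commutes with homomorphisms.

Consider the points of $\ker \Psi$ with values in the rings of integers of finite extensions of $L$. Their reductions form a subgroup of $A^\natural_{\bar{\kappa}}(\bar{\kappa})$. Let $\Lambda$ be its Zariski closure, which is an algebraic subgroup.

\begin{lemma} \label{lemma kernel}
There is a closed irreducible subvariety $Y \subseteq A^\natural_{\bar{\kappa}}$ of dimension at most $e$ such that $Y + \Lambda$ is Zariski dense in $A^\natural_{\bar{\kappa}}$.
\end{lemma}

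\begin{proof}
Since $\Psi \circ \exp = \exp \circ \, d\Psi$, the rigid generic fiber of $\ker \Psi$ contains a polydisc of dimension $2g - e$ about the origin. Take an affine neighborhood of the origin in $\ker \Psi$, and let $\mathcal{B}$ be its coordinate ring modulo $\varpi$-torsion. This ring is flat and topologically of finite type over $R$. For such a ring, $\dim \mathcal{B}/\varpi = \dim \mathcal{B}[1/p]$, and every closed point of the special fiber is the reduction of a point over a finite extension of $L$ (see \cite[\S8.3]{Bosch}). It follows that $\dim \Lambda \geq 2g - e$.

The quotient $A^\natural_{\bar{\kappa}} / \Lambda$ is therefore irreducible of dimension at most $e$. Take for $Y$ the closure of a closed point in the generic fiber of the quotient map.
\end{proof}

\subsection{Leading terms} \label{sec3.2}

Let $\breve{R}$ be the completion of the maximal unramified extension of $R$. For $t \in \cG(\breve{R})$, write $\Psi_t = t + \Psi$, and let $\bar{t}$ be the image of $t$ in $A_\kappa(\bar{\kappa})$. The reduction of the line bundle $\Psi_t^* \cL$ is the pullback to $A^\natural_{\bar{\kappa}}$ of the line bundle
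$$\cL_t = (\bar{t} + \beta)^* \cL$$
on $A_{\bar{\kappa}}$. The numerical class of $\cL_t$ does not depend on $t$.

Let $s$ be a form of degree $D$ with coefficients in $\breve{R}$, and suppose that $\Psi_t^* s$ is divisible by $\varpi^j$ for some $j \geq 0$. We write $s_j$ for the reduction of $\varpi^{-j} \Psi_t^* s$. It is a section of $\cL_t^D$ on $A^\natural_{\bar{\kappa}}$.

\begin{lemma} \label{lemma leading}
\

a) The section $s_j$ has fiber degree at most $D + j$.

b) If $s_j$ vanishes on $Y$, then $s_j = 0$.
\end{lemma}

\begin{proof}
We first describe $\Psi$ on $\widehat{\cF}$, using linear coordinates $x = (x_1, \ldots, x_g)$. Modulo $p^2$ it is a linear map $\cF \to \cV$, which we lift to a linear map $w$ over $R$. The homomorphism $\Psi|_{\widehat{\cF}} - w$ is trivial modulo $p^2$, so it equals $\exp \circ \, y$ for an additive analytic map $y$ with values in $p^2 \Lie(\cG)$. An additive power series in characteristic zero is linear. Thus
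\begin{equation} \label{eq fiber}
\Psi(x) = w(x) + \exp(y(x)),
\end{equation}
with $w$ and $y$ linear and $y$ divisible by $p^2$.

Let $\eta = (\eta_1, \ldots, \eta_\delta)$ be formal coordinates along the zero section of $\cG$, and let $\partial_y$ denote the invariant derivation attached to a tangent vector $y$. Then
$$\eta_i(\exp(y(x))) = \sum_{k \geq 1} \frac{(\partial_{y(x)}^k \eta_i)(0)}{k!}.$$
The $k$th term is homogeneous of degree $k$ in $x$. Its coefficients are divisible by $p^{2k}/k!$, and hence by $p^k$. So these series lie in $R[[px_1, \ldots, px_g]]$ and have no constant term.

Now choose a point of $A^\natural_{\bar{\kappa}}(\bar{\kappa})$, lift it to $\xi \in \cA^\natural(\breve{R})$, and put $q = \Psi_t(\xi)$. Trivialize $\cL$ and the torsor $\cG \to \cA$ near the image of $q$. Since $s$ has fiber degree at most $D$, its value at $q + w + \eta$ is a polynomial of degree at most $D$ in $w \in \cV$, with coefficients in $\breve{R}[[\eta]]$. Substituting (\ref{eq fiber}) gives
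$$s(\Psi_t(\xi + x)) = \sum_{|\alpha| \leq D} b_\alpha(x) \, w(x)^\alpha, \qquad b_\alpha \in \breve{R}[[px_1, \ldots, px_g]].$$
Modulo $\varpi^{j+1}$, each $b_\alpha$ is a polynomial of degree at most $j$. Hence $s_j$ has degree at most $D + j$ on the chosen fiber. This holds on every closed fiber, and $A_{\bar{\kappa}}$ is reduced, so (a) follows.

For (b), let $\xi$ be a point of $\cA^\natural$ over the integers of a finite extension of $\breve{R}[1/p]$. Then $s_j$ vanishes at the reduction of $\xi$ if and only if $|s(\Psi_t(\xi))| < |\varpi|^j$. This condition is unchanged when a point of $\ker \Psi$ is added to $\xi$. The zero set of $s_j$ is closed, so it is stable under translation by $\Lambda$. If it contains $Y$, it therefore contains the dense set $Y + \Lambda$.
\end{proof}

\subsection{Congruences at torsion points} \label{sec3.3}

\begin{prop} \label{prop length}
For all $N$ and all integers $D, r \geq 1$, the image of the restriction map
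$$R[X_0, \ldots, X_\nu]_D \to H^0(\cG[N], \cL^D) / p^r$$
is an $R$-module of length at most $C N^{2g - 2z} \, r \, (D + r)^e$.
\end{prop}

\begin{proof}
Lengths do not change on passing to $\breve{R}$, over which $\cG[N]$ is constant. Put $M = \breve{R}[X_0, \ldots, X_\nu]_D$. For $t \in \cG(\breve{R})$, let $M_{t, j} \subseteq M$ consist of the forms $s$ such that $\varpi^j$ divides $\Psi_t^* s$.

Let $\bar{Y}$ be the closure of $Y$ in the projective bundle compactifying $A^\natural_{\bar{\kappa}}$. By Lemma \ref{lemma leading}, the map $s \mapsto s_j|_Y$ gives an injection
$$M_{t, j} / M_{t, j+1} \hookrightarrow H^0\big(\bar{Y}, \ \cL_t^D \otimes \mathcal{O}((D + j)\infty)\big).$$
We claim that the target has dimension at most $C(D + j)^e$, with $C$ independent of $t$. This is clear if $\bar{Y}$ is a point. Otherwise, fix a projective embedding and a smooth point of $\bar{Y}$. The divisor of a nonzero section has degree at most $C(D + j)$, because the numerical class of $\cL_t$ is fixed. Its multiplicity at the chosen point is at most its degree. A section is therefore determined by its jet of order $C(D + j)$ at that point, and the claim follows from $\dim \bar{Y} \leq e$.

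Let $j_r$ be the valuation of $p^r$ with respect to $\varpi$. Summing over $j < j_r$ gives
\begin{equation} \label{eq one coset}
\mathrm{length}(M / M_{t, j_r}) \leq C r (D + r)^e.
\end{equation}

Reduction identifies $\cG[N](\breve{R})$ with $A_{\bar{\kappa}}[N]$, and it identifies the subgroup $\Psi(\cA^\natural[N])$ with $\beta(A_{\bar{\kappa}}[N])$. The index of this subgroup is the number of $N$-torsion points in $\ker \beta$. This is at most $C N^{2g - 2z}$, since $\ker \beta$ has dimension $g - z$. Let $t$ run through a set of coset representatives. A form lying in every $M_{t, j_r}$ vanishes modulo $p^r$ on all of $\cG[N]$. Adding the bounds (\ref{eq one coset}) completes the proof.
\end{proof}

\section{Lifting to characteristic zero} \label{sec4}

\subsection{An auxiliary form} \label{sec4.1}

\begin{lemma} \label{lemma auxiliary}
Suppose that $e < \delta$. For every $N$ there is a form $\Theta \in \zz[X_0, \ldots, X_\nu]$ which vanishes on $G[N]$ but not on $G$, and whose degree $D$ satisfies
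$$D^{\delta - e} \leq C N^{2g - 2z} (\log N)^{e + 1}.$$
\end{lemma}

\begin{proof}
Put $r = \lceil C_1 D \log N \rceil$. We first show that, for a suitable constant $C_1$, congruences modulo $p^r$ force exact vanishing. Let $\Theta$ be a form of degree $D$ with integer coefficients of absolute value at most $2^D$, and suppose that it vanishes modulo $p^r$ on $\cG[N]$. Let $x \in G[N](\bar{K})$.

Every $K$-conjugate of $x$ lies in $G[N]$, so at every place of $K(x)$ above $v$ we have
$$|\Theta(x)| \leq p^{-r} \max_i |X_i(x)|^D.$$
At the other finite places the same bound holds without the factor $p^{-r}$. At the infinite places it holds with the factor $2^D (D + 1)^\nu$ in its place. If $\Theta(x) \neq 0$, the product formula and Lemma \ref{lemma height} give
$$\frac{[L : \qq_p]}{[K : \qq]} \, r \log p \ \leq \ D h(x) + \log\big(2^D (D + 1)^\nu\big) \ \leq \ C D \log N.$$
We fix $C_1$ large enough to make this impossible. Then every such $\Theta$ vanishes on $G[N]$.

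Some $\delta + 1$ of the coordinates $X_i$ are algebraically independent on the cone over $G$. The monomials of degree $D$ in these coordinates are linearly independent on $G$, and there are at least $D^\delta / \delta!$ of them. Their combinations with integer coefficients in $[0, 2^D]$ number at least $2^{D^{\delta + 1}/\delta!}$. By Proposition \ref{prop length}, these combinations have at most
$$\exp\big(C N^{2g - 2z} (D \log N)^{e + 1}\big)$$
different restrictions to $\cG[N]$ modulo $p^r$.

Let $D$ be the least positive integer with $D^{\delta - e} \geq C_2 N^{2g - 2z} (\log N)^{e + 1}$. If $C_2$ is large enough, two different combinations have the same restriction. Their difference is the required form.
\end{proof}

\subsection{The quotient $A''$} \label{sec4.2}

We use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Philippon} in the following special case.

\begin{thm}[Philippon] \label{thm Philippon}
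Let $G$ be a connected commutative algebraic group over $\cc$ with a fixed embedding in projective space. There is a constant $C$ with the following property. If a form of degree $D$ vanishes on a finite subgroup $\Sigma \subset G(\cc)$ but not on $G$, then there is a connected algebraic subgroup $G' \neq G$ such that
$$\#\big((\Sigma + G') / G'\big) \leq C D^{\dim G / G'}.$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm lift}]
Put $b = 2g - 2z > 0$ and $k = \dim \Phi - \dim(\Phi_L \cap Z)$. The right side of the desired inequality is $k / b$, and we have $\delta - e = b - k \geq 0$. If $k = b$, we may take $A'' = A$. So assume that $e < \delta$.

For each $N$, apply Theorem \ref{thm Philippon} to $\Sigma = G[N]$ and the form given by Lemma \ref{lemma auxiliary}. Put $G'' = G_{\cc} / G'$, and let $A''$ and $\Phi''$ be as in Lemma \ref{lemma quotients}. The group $G'(\cc)$ is divisible, so $G[N]$ maps onto $G''[N]$, which has order $N^{2 \dim A''}$. Therefore
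$$N^{2 \dim A''} \leq C \big(N^b (\log N)^{e + 1}\big)^{\dim G'' / (b - k)}.$$
The group $G''$ depends on $N$, but the pair $(\dim A'', \dim G'')$ takes some value for infinitely many $N$. Choose a quotient with these dimensions. Comparing exponents of $N$ and using Lemma \ref{lemma quotients}, we get
$$2 \dim A'' \cdot (b - k) \leq b \dim G'' \leq b \, (2 \dim A'' - \dim \Phi'').$$
Thus $b \dim \Phi'' \leq k \cdot 2 \dim A''$, as required.
\end{proof}

\section{Passing to a constituent} \label{sec5}

A Frobenius eigenspace is usually not the image of an endomorphism of $A_\kappa$, because its eigenvalue is irrational. We deal with this by tensoring $A$ with a coefficient field and choosing $\Phi$ at just one embedding of that field. The next lemma shows that such a $\Phi$ has large image in every quotient. We write $\End^0$ for $\End \otimes \qq$.

\begin{lemma} \label{lemma semistable}
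Let $B$ be an abelian variety over $\bar{K}$, and let $E \subseteq \End^0(B)$ be a field which is its own centralizer. Let $\Phi \subseteq H(B)$ be an $E$-stable subspace, and put $\mu = \dim \Phi / \dim H(B)$. Then for every quotient $B''$ of $B$, the image of $\Phi$ in $H(B'')$ has dimension at least $\mu \dim H(B'')$.
\end{lemma}

\begin{proof}
For an abelian subvariety $B' \subseteq B$, put
$$\theta(B') = \dim(\Phi \cap H(B')) - \mu \dim H(B').$$
By the exactness of $H$, it is enough to show that $\theta(B') \leq 0$ for all $B'$. We use the usual Harder--Narasimhan argument. We have $H(B_1 + B_2) = H(B_1) + H(B_2)$ and $H((B_1 \cap B_2)^0) = H(B_1) \cap H(B_2)$, so
$$\theta(B_1 + B_2) + \theta((B_1 \cap B_2)^0) \geq \theta(B_1) + \theta(B_2).$$
The function $\theta$ takes finitely many values, and this inequality shows that a sum of two maximizers is a maximizer. Hence there is a largest maximizer $B'$.

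The group $E^\times$ permutes the abelian subvarieties of $B$ and preserves $\theta$, so $B'$ is $E$-stable. By the $E$-equivariant form of Poincar\'e's reducibility theorem, $B'$ is the image of an idempotent of $\End^0(B)$ commuting with $E$. This idempotent lies in $E$, so $B'$ is $0$ or $B$. In either case $\theta(B') = 0$.
\end{proof}

Recall that $\pi$ acts semisimply on $D_\sigma(V)$.

\begin{prop} \label{prop filtered}
Let $W$ be as in Theorem \ref{thm main}. Let $S$ be a set of Frobenius eigenvalues of $W$, and let $D_S \subseteq D_\sigma(W)$ be the sum of the corresponding eigenspaces. Then
$$\dim\big(D_S \cap \Fil^0 D_\sigma(W)\big) \leq \frac{\dim D_S}{n} \, m_\sigma(W).$$
\end{prop}

\begin{proof}
We may assume that $0 < \dim D_S < n$. Let $\overline{\qq}$ be the algebraic closure of $\qq$ in $\qp$. By Faltings' theorem, $W$ is the image of an idempotent of $\End_K^0(A) \otimes \qp$. This algebra is a product of matrix algebras, so every idempotent in it is conjugate to one defined over $\overline{\qq}$. Replacing $W$ by an isomorphic subrepresentation, we may therefore assume that
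$$W = \varepsilon V, \qquad \varepsilon = \varepsilon^2 \in \End_K^0(A) \otimes E,$$
where $E \subset \overline{\qq}$ is a number field. We enlarge $E$ so that it contains the Frobenius eigenvalues of $W$.

The abelian variety $A \otimes_{\zz} \mathcal{O}_E \cong A^{[E : \qq]}$ carries an action of $\End_K(A) \otimes \mathcal{O}_E$. Let $B$ be the image of a nonzero integer multiple of $\varepsilon$ lying in this ring. Then $B$ has good reduction at $v$ and an action of $\mathcal{O}_E$. The centralizer of $E$ in $\End^0(B_{\bar{K}})$ is
$$\varepsilon \big(\End^0(A_{\bar{K}}) \otimes E\big) \varepsilon.$$
After extension of scalars from $E$ to $\qp$, this algebra acts faithfully on $W$ and commutes with an open subgroup of $\Gamma_K$. Since $W$ is strongly irreducible, the centralizer is $E$.

The action of $E$ gives a decomposition
$$H(B) \otimes_{K, \sigma} \qp = \bigoplus_{\tau : E \to \qp} H_\tau.$$
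If $\tau_0$ denotes the inclusion, Proposition \ref{prop crystalline}(b) identifies $H_{\tau_0}$ with $D_\sigma(W)$, compatibly with $\pi$ and the filtration. Traces of endomorphisms of an abelian variety are rational, so all the $H_\tau$ have the same dimension. Thus $\dim H(B) = [E : \qq] \, n$.

Let $P \in \mathcal{O}_E[X]$ be the product of the factors $X - \alpha$ over the Frobenius eigenvalues $\alpha \notin S$ of $W$. Put $\beta = P(\pi) \in \End(B_\kappa)$, and let $Z$ be its image in $H(B) \otimes_{K, \sigma} \qp$. This space is $E$-stable, and $Z \cap H_{\tau_0} = D_S$. By Proposition \ref{prop crystalline}(a), it is the crystalline homology of the abelian variety $\beta(B_\kappa)$, on which $\mathcal{O}_E$ acts. The rationality of traces now gives $\dim Z = [E : \qq] \dim D_S$. In particular, $\beta$ is not an isogeny.

We extend scalars to the number field $K' = \sigma(K) E \subset \qp$, with the place given by this inclusion, and keep the same $\beta$. Let $\Phi \subseteq F(B_{K'})$ be the $K'$-subspace on which $E$ acts through $\tau_0$. It is $E$-stable and spans $\Fil^0 D_\sigma(W)$, so
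$$\mu := \frac{\dim \Phi}{\dim H(B)} = \frac{m_\sigma(W)}{[E : \qq] \, n}.$$
Apply Theorem \ref{thm lift} to $B_{K'}$, $\Phi$ and $\beta$, and apply Lemma \ref{lemma semistable} to the resulting quotient. We obtain
$$\mu \leq \frac{\dim \Phi - \dim(\Phi_{\qp} \cap Z)}{\dim H(B) - \dim Z}.$$
Since $\dim \Phi = \mu \dim H(B)$, this says that $\dim(\Phi_{\qp} \cap Z) \leq \mu \dim Z$. The left side is $\dim(D_S \cap \Fil^0 D_\sigma(W))$, and the right side is $m_\sigma(W) \dim D_S / n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $S$ be the set of Frobenius eigenvalues of $U$. Then $\dim D_S = n(U)$ and $\Fil^0 D_\sigma(U) \subseteq D_S \cap \Fil^0 D_\sigma(W)$. So (a) follows from Proposition \ref{prop filtered}.

From now on, assume that the eigenvalues are distinct. Suppose that $W = U \oplus U'$ as a $\Gamma_v$-representation. The inequalities of (a) for $U$ and $U'$ add up to an equality, so each of them is an equality:
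$$n \cdot m_\sigma(U) = \dim U \cdot m_\sigma(W) \quad \text{for all } \sigma.$$
It follows that $n$ divides $c \dim U$. If $0 < m_\sigma(W) < n$ for some $\sigma$, then $c < n$, so $\dim U \neq 1$. If $c = 1$, then $W|_{\Gamma_v}$ is indecomposable. The algebra $\End_{\Gamma_v}(W)$ acts faithfully on $D_\sigma(W)$ and commutes with Frobenius, so it consists of diagonal matrices in an eigenbasis. It is therefore a product of copies of $\qp$, and when $c = 1$ there is only one factor. This proves (b).

Finally, $U = W^{I_v}$ is an unramified $\Gamma_v$-subrepresentation, so $m_\sigma(U) = \dim U = n(U)$. If $m_\sigma(W) < n$, part (a) forces $U = 0$. This proves (c).
\end{proof}

\section{An application} \label{sec6}

We finish by showing that, for a large class of abelian varieties, one decomposition group already determines the endomorphism ring.

\begin{thm} \label{thm local Tate}
Let $A$ be an abelian variety over a number field $K$ such that $\End^0(A_{\bar{K}}) = \End^0_K(A)$ is a field $E$, and put $n = 2 \dim A / [E : \qq]$. Assume that each embedding $E \to \bar{K}$ occurs in $\Lie(A) \otimes \bar{K}$ with multiplicity prime to $n$. Let $v \mid p$ be a place of good reduction at which the characteristic polynomial of Frobenius is squarefree. Then the natural map
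$$\End(A) \otimes \zz_p \to \End_{\Gamma_v}(T_p(A))$$
is an isomorphism.
\end{thm}

\begin{proof}
Write $V = \bigoplus_\tau W_\tau$, where $\tau$ runs through the embeddings $E \to \qp$. Each $W_\tau$ has dimension $n$ and is strongly irreducible by Faltings' theorem. By Proposition \ref{prop crystalline}(b), the number $n - m_\sigma(W_\tau)$ is the multiplicity of $\tau$ in $\Lie(A) \otimes_{K, \sigma} \qp$, so it is prime to $n$. Theorem \ref{thm main}(b) then gives $\End_{\Gamma_v}(W_\tau) = \qp$.

Different $W_\tau$ have no Frobenius eigenvalue in common, so there are no nonzero $\Gamma_v$-maps between them. Hence $\End_{\Gamma_v}(V) = E \otimes \qp$, and the map in the statement is injective with finite cokernel. That cokernel is also torsion-free, because an endomorphism of $A$ which kills $A[p]$ is divisible by $p$.
\end{proof}

\begin{cor}
Let $K$ be a number field containing a primitive cube root of unity $\zeta$. Let $f \in K[x]$ have degree $d \geq 5$ and Galois group $S_d$, where $d \not\equiv 1 \pmod 3$. Let $J$ be the Jacobian of the curve $y^3 = f(x)$. At every place $v \mid p$ of good reduction where the characteristic polynomial of Frobenius is squarefree, we have
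$$\End_{\Gamma_v}(T_p(J)) = \zz[\zeta] \otimes \zz_p.$$
\end{cor}

\begin{proof}
Zarhin \cite{Zarhin04} proved that $\End(J_{\bar{K}}) = \zz[\zeta]$. The two embeddings of $\qq(\zeta)$ occur in $\Lie(J)$ with multiplicities $k$ and $2k + 1$ if $d = 3k + 2$, and with multiplicities $k - 1$ and $2k - 1$ if $d = 3k$. In both cases the two numbers are coprime and their sum is $n$, so Theorem \ref{thm local Tate} applies.
\end{proof}

\end{document}
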